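\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Conj}[subsection]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\Lam}{\Lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Birkhoff's reduction problem: standard forms of degree $7r/4$}
\author{Claude}
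\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a linear differential system of size $n$ and Poincar\'e rank $r$
is meromorphically equivalent to a polynomial system of degree at most
$\lceil 7r/4+7/n\rceil$. The main tool is an inequality which shows that two
suitably chosen logarithmic extensions of an irreducible connection cannot both
be very unstable. We complement this by systems which require degree at least
$3r/2$. In particular, the meromorphic version of Birkhoff's problem has a
negative answer.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Birkhoff standard form}
Let $r\geq1$ be an integer. Consider a system of $n$ linear differential equations
\begin{equation}\label{system}
z\frac{dY}{dz}=A(z)Y,\qquad A(z)=z^r\sum_{j\geq0}A_jz^{-j},
\end{equation}
where the series converges near $z=\infty$. Such a system is said to have
Poincar\'e rank at most $r$. Two systems are {\em meromorphically equivalent}
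if they are related by a substitution $Y\mapsto G(z)Y$, where $G$ is an
invertible matrix over the field of meromorphic germs at $\infty$. A system is
in {\em standard form} if its matrix is a polynomial in $z$. We denote by
$\beta(A)$ the least degree of a standard form equivalent to \eqref{system}.

Birkhoff \cite{Bi} asserted that a standard form can always be reached with $G$
holomorphic and invertible at $\infty$. This was disproved by Gantmacher
\cite{Ga} and Masani \cite{Ma}. The question which survived, known as
Birkhoff's reduction problem, is whether $\beta(A)\leq r$ for all $A$.
We refer to \cite{Ba2} for a survey, and to \cite{BMM} for its relation to the
Riemann--Hilbert problem. Here are the principal known results.

\begin{Thm}\label{known}
One has $\beta(A)\leq r$ in each of the following cases:
\begin{enumerate}
\item the eigenvalues of $A_0$ are distinct {\em (Turrittin \cite{Tu})};
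\item $n\leq3$ {\em (Jurkat--Lutz--Peyerimhoff \cite{JLP}, Balser \cite{Ba1})};
\item the system is irreducible, or it has two irreducible blocks and $n=4,5$
{\em (Bolibruch \cite{Bo1}, \cite{Bo2})}.
\end{enumerate}
For an arbitrary system, $\beta(A)\leq nr$
{\em (Gontsov--Vyugin \cite[\S3]{GV})}.
\end{Thm}

\subsection{Results}
We ask how large $\beta(A)$ can be when nothing is assumed about the system.
Our main theorem is the following.

\begin{Thm}\label{main}
Every system \eqref{system} satisfies
$$\beta(A)\leq\Big\lceil\frac{7r}{4}+\frac7n\Big\rceil.$$
\end{Thm}

Some factor greater than $1$ in front of $r$ is unavoidable:

\begin{Prop}\label{lower}
For every $r\geq1$ and every even $n\geq4r+12$ there is a system \eqref{system}
with $\beta(A)\geq3r/2$.
\end{Prop}

Let $\beta(r)$ be the supremum of $\beta(A)$ over all systems \eqref{system} of
all sizes. The two statements, together with Theorem~\ref{known}(2), give
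$$\frac{3r}2\leq\beta(r)\leq\frac{7r}4+\frac52.$$
Thus Birkhoff's question has a negative answer, and the order of growth of
$\beta(r)$ is linear. We have not determined the optimal constant. We expect
that it is the lower one.

\begin{Conj}
$\beta(r)=3r/2+O(1)$.
\end{Conj}

\subsection{The method}
We use Bolibruch's approach \cite{AB}, \cite{BMM}. The system is extended to a
connection on $\CC^*$, and one looks for lattices at $0$ and $\infty$ which
define a trivial vector bundle on $\PP^1$. Roughly speaking, we show that
raising the Poincar\'e rank by $s$ is enough to trivialize any bundle whose
splitting type is dominated by an arithmetic progression with step $s$. The
model for this statement is Rosenbrock's theorem in control theory \cite{Ro}.

For an irreducible connection the splitting type is always dominated by a
progression with step $r$. The extreme case is that of an oper (cf.\ \cite{JP}),
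and this estimate alone leads to the factor $2$. The new point is that the step
can be lowered to $3r/4$ by a modification at $0$ along an invariant subspace
of half the dimension (Theorem~\ref{two} and Corollary~\ref{threequarters}).
This modification is small enough to be carried out when the irreducible
connection is a large composition factor of a reducible one.

\subsection{Structure of the paper}
Section~\ref{S:bundles} restates the problem in terms of vector bundles.
Section~\ref{S:irr}, the heart of the paper, treats irreducible connections.
Section~\ref{S:inf} constructs the lattices at $\infty$. Theorem~\ref{main} is
proved in Section~\ref{S:general}, and Proposition~\ref{lower} in
Section~\ref{S:lower}.

\section{Connections and vector bundles}\label{S:bundles}

\subsection{Lattices}\label{lattices}
Put $t=z^{-1}$, $K=\CC(z)$, $\CO_0=\CC[[z]]$, $\CO_\infty=\CC[[t]]$, and let
$\CK_0,\CK_\infty$ be the fraction fields of $\CO_0,\CO_\infty$.
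A {\em connection} is a free $\CC[z,z^{-1}]$-module $M$ of finite rank with a
$\CC$-linear operator $\theta$ such that $\theta(fx)=zf'x+f\theta x$.
We write $M_K,M_0,M_\infty$ for its extensions of scalars to
$K,\CK_0,\CK_\infty$. Subconnections of $M$ correspond to $\theta$-stable
subspaces of $M_K$.

An $\CO_0$-lattice $\Lam\subset M_0$ is {\em logarithmic} if
$\theta\Lam\subset\Lam$. An $\CO_\infty$-lattice $L\subset M_\infty$ is an
{\em $R$-lattice} if $t^R\theta L\subset L$. Both properties pass to the
induced lattices in subquotients. All our connections are assumed to possess a
logarithmic lattice. They then possess a {\em Deligne lattice}: a logarithmic
$\Lam$ such that the eigenvalues of $\theta$ on $\Lam/z\Lam$ have real parts in
$[0,1)$. It has a basis in which the matrix of $\theta$ is constant \cite{De}.
In particular, $M_0$ has $\theta$-stable $\CK_0$-subspaces of all dimensions.

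A pair of lattices $\Lam,L$ extends $M$ to a vector bundle $E(\Lam,L)$ on
$\PP^1$. A subspace of $M_K$ determines a subbundle, which we denote by the same
letter. The slope of a bundle $E$ is denoted by $\mu(E)$.

\begin{Lem}\label{translate}
The system \eqref{system} is the germ at $\infty$ of a connection $M$ which has
a logarithmic lattice and an $r$-lattice. The number $\beta(A)$ is the least
$R\geq0$ such that $E(\Lam,L)$ is trivial for some logarithmic $\Lam$ and some
$R$-lattice $L$.
\end{Lem}

\begin{proof}
This is standard, cf.\ \cite{BMM}. Extend the local system of solutions to
$\CC^*$, take a logarithmic extension at $0$ and the given extension at
$\infty$, and apply GAGA. This produces $M$. If $E(\Lam,L)$ is trivial, the
matrix of $\theta$ in a basis of global sections has entries in
$\CC[z,z^{-1}]\cap\CO_0\cap z^R\CO_\infty$, so it is a polynomial of degree at
most $R$. Conversely, an equivalence at $\infty$ between $M$ and a standard form
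continues analytically to $\CC^*$. It is meromorphic at $0$, since both
singularities there are regular. Hence it is an isomorphism of connections, and
the standard basis spans the required lattices.
\end{proof}

From now on we write $\beta(M)$ for $\beta(A)$.

\subsection{Exponents}
Let $\ct$ denote the constant term of a Laurent series. For a lattice $L$ in a
differential module of dimension $n$ over $\CK_\infty$ or $\CK_0$ we put
$$\ex(L)=\frac1n\operatorname{Re}\ct\tr\Theta,$$
where $\Theta$ is the matrix of $\theta$ in a basis of $L$. A change of basis
$g$ adds $\theta(\det g)/\det g$ to the trace. So $\ex$ is well defined, and
passing to a sublattice of colength $c$ changes it by $-c/n$ at $\infty$ and by
$c/n$ at $0$. It follows that
\begin{equation}\label{slope}
\mu(E(\Lam,L))=\ex(L)-\ex(\Lam),
\end{equation}
because both sides vanish for the lattices spanned by a basis of $M$.

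\subsection{Balanced bundles}
For $x\in\RR^n$ and a set $I$ of $k$ indices put
$\delta_I(x)=\sum_{i\in I}x_i-\frac kn\sum_ix_i$. We call $x$
{\em $\sigma$-balanced} if
$$\delta_I(x)\leq\sigma\,\frac{k(n-k)}2\quad\text{for all }I.$$
Equality holds for the $k$ largest terms of a progression with step $\sigma$.
A bundle $E$ of rank $n$ on $\PP^1$ is $\sigma$-balanced if its splitting type
is. Equivalently, $\deg F-k\mu(E)\leq\sigma k(n-k)/2$ for all subbundles $F$,
where $k$ is the rank of $F$.

\begin{Lem}\label{balanced}
\begin{enumerate}
\item If $E$ is filtered by subbundles and $\operatorname{gr}E$ is
$\sigma$-balanced, then so is $E$.
\item Let $x\in\RR^n$ be a concatenation of $r$-balanced vectors of mean zero
and of lengths $d_i\leq d$. Then $x$ is $(rd/n)$-balanced.
\item If the entries of $x\in\RR^n$ lie in an interval of length $\ell$, then
$|\delta_I(x)|\leq\ell k(n-k)/n$.
\end{enumerate}
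\end{Lem}

\begin{proof}
(1) The subsheaf $\operatorname{gr}F\subset\operatorname{gr}E$ has the same rank
and degree as $F$.

(2) Let $I$ contain a fraction $\xi_i$ of the $i$-th block. By concavity of
$\xi(1-\xi)$,
$$\delta_I(x)\leq\frac r2\sum_id_i^2\xi_i(1-\xi_i)
\leq\frac{rd}2\cdot\frac{k(n-k)}n.$$

(3) The number $\delta_I(x)$ is $k(n-k)/n$ times the difference between the
means of $x$ over $I$ and over its complement.
\end{proof}

\section{Irreducible connections}\label{S:irr}

Throughout this section $U$ is an irreducible connection of rank $d$ with a
fixed $r$-lattice $L$. For a logarithmic lattice $\Lam$ we write
$E_\Lam=E(\Lam,L)$. The operator $\theta$ maps $E_\Lam$ to
$E_\Lam(r\cdot\infty)$.

\subsection{The flag of a vector}
For $0\ne y\in U_K$ let $F_k(y)$ be the $K$-span of
$y,\theta y,\ldots,\theta^{k-1}y$. Since $U$ is irreducible, $\dim F_k(y)=k$
for $0\leq k\leq d$. Taking degrees in $E_\Lam$, we define the {\em defect}
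$$D_{\Lam,y}(k)=r\,\frac{k(d-k)}2-\deg F_k(y)+k\mu(E_\Lam),$$
and extend it to $[0,d]$ by linear interpolation. It depends only on $\Lam$ and
the line $Ky$, and it vanishes at $0$ and $d$.

For $0<k<d$ the operator $\theta$ induces a nonzero morphism of line bundles
$F_k/F_{k-1}\to(F_{k+1}/F_k)(r\cdot\infty)$. The number of its zeros is
$2D_{\Lam,y}(k)-D_{\Lam,y}(k-1)-D_{\Lam,y}(k+1)$. Therefore
{\em $D_{\Lam,y}$ is concave and nonnegative}.

Beyond the step $r/2$, these flags account for all the instability of $E_\Lam$:

\begin{Lem}\label{flags}
Let $\sigma>r/2$. If $D_{\Lam,y}(k)\geq(r-\sigma)k(d-k)/2$ for all $y\ne0$ and
all integers $0<k<d$, then $E_\Lam$ is $\sigma$-balanced. In particular,
$E_\Lam$ is always $r$-balanced.
\end{Lem}

\begin{proof}
For a subspace $F\subset U_K$ of dimension $k$ put
$e(F)=\deg F-k\mu(E_\Lam)-\sigma k(d-k)/2$. Suppose that the maximum of $e$ is
positive, and let it be attained at $F$. Then $0<k<d$. Put $F^+=F+\theta F$ and
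$F^-=\{x\in F:\theta x\in F\}$. The operator $\theta$ induces a $K$-linear
isomorphism $F/F^-\to F^+/F$. The dimension $q$ of these spaces is positive by
irreducibility. On the level of bundles we get an injection
$F/F^-\to(F^+/F)(r\cdot\infty)$, whence
$$0\geq e(F^+)+e(F^-)-2e(F)\geq-rq+\sigma q^2.$$
Thus $q\leq r/\sigma<2$, and $q=1$.

A subspace $F$ with $\dim F^+/F=1$ is of the form $F_k(y)$. This is clear for
$k=1$. For $k>1$ the space $F^-$ has dimension $k-1$, and $(F^-)^+\subset F$.
By irreducibility $(F^-)^+=F$. By induction $F^-=F_{k-1}(y)$, and so
$F=F_k(y)$. But the hypothesis says that $e(F_k(y))\leq0$, a contradiction.
\end{proof}

\subsection{The lattice of a vector}
For lattices $A,B\subset U_0$ we write $\pos(A,B)=(x_1\leq\ldots\leq x_d)$ if
$A$ has a basis $(e_i)$ such that $(z^{x_i}e_i)$ is a basis of $B$. We put
$\dist(A,B)=\|\pos(A,B)\|$, where $\|\cdot\|$ is the $\ell^1$-norm. Each $x_i$
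is monotone with respect to inclusion in $A$ and in $B$. So replacing $A$ or
$B$ by a sublattice of colength one changes exactly one $x_i$, and by $1$.
Joining $A$ to $A'$ through $A\cap A'$, and $B$ to $B'$ through $B\cap B'$, we
get
\begin{equation}\label{lipschitz}
\|\pos(A,B)-\pos(A',B')\|\leq\dist(A,A')+\dist(B,B').
\end{equation}

For $y\ne0$ put $\Lam_y=\sum_{j\geq0}\CO_0\theta^jy$. The next lemma is a
version of Levelt's description of the exponents at a regular singular point
(cf.\ \cite{AB}).

\begin{Lem}\label{levelt}
$\Lam_y$ is a logarithmic lattice. Put $D^\circ_y=D_{\Lam_y,y}$. Then for every
logarithmic $\Lam$
$$D_{\Lam,y}(d/2)=D^\circ_y(d/2)+\frac12\min_{c\in\ZZ}\dist(z^c\Lam,\Lam_y).$$
\end{Lem}

\begin{proof}
Write $F_i$ for $F_i(y)\otimes\CK_0$. Choose a basis $(e_i)$ of $\Lam$ and
integers $x_i$ such that $e_i\in F_i$ and
$\theta^{i-1}y\equiv z^{x_i}e_i\bmod F_{i-1}$. Applying $\theta$ we see that
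$\theta e_i\equiv z^{x_{i+1}-x_i}e_{i+1}\bmod F_i$ for $i<d$. As
$\theta e_i\in\Lam$, we conclude that $x_{i+1}\geq x_i$, and
$$\theta(z^{x_i}e_i)\in z^{x_{i+1}}e_{i+1}+\sum_{l\leq i}\CO_0z^{x_i}e_l$$
(the first term is absent for $i=d$). So the lattice with the basis
$(z^{x_i}e_i)$ is logarithmic. It contains $y,\ldots,\theta^{d-1}y$, and these
vectors are unitriangular in that basis. Hence it equals $\Lam_y$.

When we pass from $E_{\Lam_y}$ to $E_\Lam$, the degree of $F_k(y)$ grows by
$x_1+\ldots+x_k$. Thus
$$D_{\Lam,y}(k)-D^\circ_y(k)=\frac kd\sum_{i\leq d}x_i-\sum_{i\leq k}x_i.$$
The interpolated value of the right hand side at $d/2$ is
$\frac12\sum_i|x_i-c|$, where $c=x_{\lceil d/2\rceil}$. This $c$, being a
median, minimizes the sum.
\end{proof}

\subsection{The half-dimensional modification}\label{modif}
Put
$$h=\lfloor d/2\rfloor,\qquad m=\lfloor rd/2\rfloor.$$
Let $\Lam$ be a logarithmic lattice, and let $V\subset U_0$ be a $\theta$-stable
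$\CK_0$-subspace of dimension $h$. Then
$$\Lam'=\Lam+z^{-m}(\Lam\cap V)$$
is a logarithmic lattice. The vector $\pos(\Lam,\Lam')$ has $h$ entries equal
to $-m$, and its other entries are zero.

\begin{Thm}\label{two}
For any nonzero $y,y'\in U_K$ we have
$$D_{\Lam,y}(d/2)+D_{\Lam',y'}(d/2)\geq\frac{mh}2.$$
\end{Thm}

\subsection{Plan of the proof}
If $y=y'$, the theorem follows from Lemma~\ref{levelt} and the triangle
inequality. In general, $y$ and $y'$ are tied by a differential relation of some
order $g\leq d/2$, which we study in \ref{relation}. The triangle inequality
then loses an amount proportional to $g$ (see \ref{local}). On the other hand,
a large $g$ means that the two flags are transversal over a long range. This
forces a gain proportional to $g$ (see \ref{global}). For $m\leq rd/2$ the gain
covers the loss.

\subsection{The shortest relation}\label{relation}
For dimension reasons $F_{h+1}(y)\cap F_{d-h}(y')\ne0$. Choose
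$0\leq a\leq h$ and $0\leq b\leq d-h-1$ with $F_{a+1}(y)\cap F_{b+1}(y')\ne0$
and with $a+b$ minimal. Then
$$Py=Qy'\ne0$$
for some $P,Q\in K[\theta]$ of orders exactly $a$ and $b$. We put
$g=\max(a,b)$, so that $g\leq d/2$.

For $l\geq b+1$ put $G_l=F_a(y)+F_l(y')$. The relation shows that
$\theta^ay\in G_l$, so $G_l+\theta G_l=G_{l+1}$. By minimality,
$\dim G_{b+1}=a+b+1$. By irreducibility, the dimension of $G_l$ grows by one at
each step until it reaches $d$. Hence $G_{d-a}=U_K$. The same argument applies
with $y$ and $y'$ interchanged, and we obtain
\begin{equation}\label{transversal}
U_K=F_k(y)\oplus F_{d-k}(y')\qquad\text{for }k=a\text{ and }k=d-b.
\end{equation}

Multiplying $y$ and $y'$ by powers of $z$ does not affect the theorem. Since
$P(\theta)z^{-c}=z^{-c}P(\theta-c)$, we may assume that the coefficients of $P$
lie in $\CO_0$ and are not all divisible by $z$, and likewise for $Q$. Then
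$Py\in\Lam_y\cap\Lam_{y'}$. The $\CC[\theta]$-module
$\Lam_y/((\Lam_y\cap\Lam_{y'})+z\Lam_y)$ is generated by $y$ and is killed by
the nonzero polynomial $P|_{z=0}$. So its dimension is at most $a$. This
dimension is the number of positive entries of
$$\kappa=\pos(\Lam_y,\Lam_{y'}).$$
Arguing in the same way with $Q$, we find that
\begin{equation}\label{support}
\kappa\text{ has at most $g$ positive and at most $g$ negative entries.}
\end{equation}

\subsection{The global estimate}\label{global}
Let $N$ and $N'$ be the colengths of $\Lam_y$ and $\Lam_{y'}$ in
$\Sigma=\Lam_y+\Lam_{y'}$. Then $N+N'=\|\kappa\|$. The function
$$\Phi(k)=D^\circ_y(k)+D^\circ_{y'}(d-k)+\frac kdN+\frac{d-k}dN'$$
is concave on $[0,d]$. Regard $F_k(y)$ as a subbundle of $E_{\Lam_y}$, and
$F_{d-k}(y')$ as a subbundle of $E_{\Lam_{y'}}$. The definition of the defect
gives
$$\deg F_k(y)+\deg F_{d-k}(y')=\deg E_\Sigma+rk(d-k)-\Phi(k).$$
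For $k=a$ and $k=d-b$ the direct sum of these two bundles is a subsheaf of full
rank in $E_\Sigma$, by \eqref{transversal}. Hence $\Phi(k)\geq rk(d-k)$ at these
two points.

The function $k(d-k)-(k-a)(d-b-k)$ is linear in $k$, and it agrees with
$k(d-k)$ at the same two points. Since $a\leq d/2\leq d-b$, concavity yields
$$\Phi(d/2)\geq r\Big(\frac{d^2}4-\Big(\frac d2-a\Big)\Big(\frac d2-b\Big)\Big)
\geq\frac{rdg}2\geq mg.$$
In other words,
\begin{equation}\label{globalineq}
D^\circ_y(d/2)+D^\circ_{y'}(d/2)\geq mg-\frac12\|\kappa\|.
\end{equation}

\subsection{The local estimate}\label{local}
Let $c,c'\in\ZZ$ and $\eta=\pos(z^c\Lam,z^{c'}\Lam')$. The vector $\eta$ has
$h$ entries equal to some $\alpha$ and $d-h\geq h$ entries equal to $\alpha+m$.
Let $\rho$ be the distance from $0$ to the interval $[\alpha,\alpha+m]$. Then
$\|\eta\|\geq mh+d\rho$.

Let $J$ be the set of $i$ with $\eta_i\kappa_i>0$. For $i\notin J$ we have
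$|\eta_i-\kappa_i|=|\kappa_i|+|\eta_i|$. For $i\in J$ we have
$|\eta_i-\kappa_i|\geq|\kappa_i|-|\eta_i|$. By \eqref{support},
$$\sum_{i\in J}|\eta_i|\leq g\max(\alpha+m,0)+g\max(-\alpha,0)=g(m+\rho).$$
Using \eqref{lipschitz} and $2g\leq d$, we get
\begin{align*}
\dist(z^c\Lam,\Lam_y)+\dist(z^{c'}\Lam',\Lam_{y'})
&\geq\|\eta-\kappa\|\geq\|\kappa\|+mh+d\rho-2g(m+\rho)\\
&\geq\|\kappa\|+mh-2mg.
\end{align*}
Minimize over $c,c'$, divide by $2$, and add \eqref{globalineq}. By
Lemma~\ref{levelt}, the result is the inequality of Theorem~\ref{two}.\qed

\begin{Cor}\label{threequarters}
At least one of the bundles $E_\Lam$, $E_{\Lam'}$ is
$\big(r-\frac m{2d}\big)$-balanced.
\end{Cor}

\begin{proof}
By Theorem~\ref{two}, for one of the two lattices the defect $D$ of
{\em every} nonzero vector satisfies $D(d/2)\geq mh/4$. For an integer $0<k<d$
we have $\max(k,d-k)\leq d-1\leq2h$. So concavity gives
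$$D(k)\geq\frac{2\min(k,d-k)}d\cdot\frac{mh}4\geq\frac m{2d}\cdot\frac{k(d-k)}2.$$
Since $r-\frac m{2d}\geq\frac{3r}4>\frac r2$, Lemma~\ref{flags} applies.
\end{proof}

\section{Lattices at infinity}\label{S:inf}

\subsection{Cyclic lattices}
Put $X=t^r\theta$. We have $X(t^ix)=t^iXx-it^{i+r}x$, and $r\geq1$. An
$r$-lattice $L$ is called {\em cyclic} if the operator induced by $X$ on $L/tL$
has a cyclic vector. In this case all the lattices $t^cL$ are cyclic.

\begin{Prop}\label{cyclic}
Let $N$ be a differential module over $\CK_\infty$ which has an $r$-lattice,
and let $0=N_0\subset\ldots\subset N_l=N$ be a composition series. There is a
cyclic $r$-lattice $L\subset N$ such that the induced lattices
$L_j\subset N_j/N_{j-1}$ satisfy $0\leq\ex(L_j)<1$.
\end{Prop}

\begin{proof}
Let $l=1$ and $0\ne u\in N$. The module $\sum_j\CO_\infty X^ju$ spans $N$, and
it lies in a multiple of an $r$-lattice. So it is a cyclic $r$-lattice. We
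multiply it by a suitable power of $t$.

Let $l>1$. By induction we have lattices $L'\subset N'=N_1$ and
$L''\subset N''=N/N_1$ with the required properties. Put $W=\Hom(N'',N')$ and
$W_\CO=\Hom(L'',L')$. We claim that
\begin{equation}\label{surj}
W=\theta W+t^{1-r}W_\CO.
\end{equation}
A $\CC$-linear functional on $W$ which kills a lattice has the form
$C\mapsto\ct\tr(Cf)$ for some $f\in\Hom(N',N'')$. It kills the right hand side
of \eqref{surj} only if $f$ commutes with $\theta$ and $f(L')\subset t^rL''$.
Suppose that such an $f$ is nonzero, and let $j$ be minimal with
$f(N')\subset N_j/N_1$. Then $f$ induces an isomorphism $N'\to N_j/N_{j-1}$
which maps $L'$ into $t^rL_j$. Hence $\ex(L')\leq\ex(L_j)-r<0$. This
contradiction proves \eqref{surj}.

Let $u\in L'$ and $v\in L''$ be cyclic vectors modulo $t$, and let
$k=\dim N''$. Define $C_0\in W_\CO$ by $C_0(X^jv)=0$ for $j<k-1$ and
$C_0(X^{k-1}v)=u$. A $\CK_\infty$-linear section $\iota:N''\to N$ gives an
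element $C=\theta\iota-\iota\theta\in W$. By changing $\iota$ we can add any
element of $\theta W$ to $C$. So by \eqref{surj} we can achieve
$t^rC\in C_0+tW_\CO$. Then $L=\iota(L'')\oplus L'$ is an $r$-lattice. The
$\CC[X]$-submodule of $L/tL$ generated by $\iota v$ contains $\iota(X^jv)$ for
$j<k$. Therefore it contains $u$, and it is the whole of $L/tL$.
\end{proof}

\begin{Prop}\label{shear}
Let $M$ be a connection of rank $n$ with a logarithmic lattice $\Lam$ and a
cyclic $r$-lattice $L$. Let $s\geq1$ be an integer. If $E(\Lam,L)$ is
$(s-2/n)$-balanced, then $\beta(M)\leq r+s$.
\end{Prop}

We prove this in the three remaining subsections of the section.

\subsection{A family of lattices}
Let $b_0\leq\ldots\leq b_{n-1}$ be the splitting type of $E=E(\Lam,L)$. Let
$H=M\cap\Lam$ be the module of sections of $E$ over $\CC$. There is a basis
$(e_j)$ of $L$ such that
\begin{equation}\label{H}
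H=\bigoplus_j\CC[z]\,t^{b_j}e_j.
\end{equation}
Take an increasing progression of $n$ integers with step $s$, and subtract $1$
from several of its last terms. In this way we can get integers
$a_0,\ldots,a_{n-1}$ with $0\leq a_{j+1}-a_j\leq s$ and $\sum a_j=\sum b_j$.
By Lemma~\ref{balanced}(3) and the hypothesis,
\begin{equation}\label{dominance}
\sum_{j<k}a_j\leq k\mu(E)-\Big(s-\frac2n\Big)\frac{k(n-k)}2\leq\sum_{j<k}b_j
\qquad(0\leq k\leq n).
\end{equation}

Let $v\in L$ be cyclic modulo $t$. Then $v,\ldots,X^{n-1}v$ is a basis of $L$,
and we put
$$L_v=\bigoplus_{j=0}^{n-1}\CO_\infty t^{a_j}X^jv.$$
This is an $(r+s)$-lattice, because $a_{j+1}\leq a_j+s$ and
$t^{a_{n-1}}L\subset L_v$. The bundle $E(\Lam,L_v)$ has degree zero. So it is
trivial as soon as $H\cap tL_v=0$.

Fix an integer $T$ larger than all $a_j$ and $b_j$, and put
$$\mathsf A=\{(i,j):a_j<i<T\},\qquad\mathsf B=\{(i,j):b_j<i<T\}.$$
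These sets have the same cardinality. The vectors $t^iX^jv$ with
$(i,j)\in\mathsf A$ form a basis of $tL_v/t^TL$. The vectors $t^ie_j$ with
$(i,j)\in\mathsf B$ form a basis of $M_\infty/(H\oplus t^TL)$. For any $v\in L$
let $\Delta(X,v)$ be the determinant of the matrix whose entries are the
coefficients of $t^{i'}e_{j'}$ in $t^iX^jv$, for $(i,j)\in\mathsf A$ and
$(i',j')\in\mathsf B$. It is a polynomial in finitely many coefficients of $v$.
If $v$ is cyclic modulo $t$ and $\Delta(X,v)\ne0$, then $H\cap tL_v=0$. Since
cyclicity is a nonempty Zariski open condition, it suffices to show that the
polynomial $\Delta(X,\cdot)$ is nonzero, for a convenient choice of $(e_j)$.

\subsection{Degeneration}
Let $\bar v\in L/tL$ be a cyclic vector. The coordinates of
$\exp(\xi X)\bar v$ in the basis $(e_j)$ are linearly independent entire
functions of $\xi$. So for every $k$ the Wronskian of the first $k$ of them is
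not identically zero. Replacing $\bar v$ by $\exp(\xi X)\bar v$ for a general
$\xi$, we may assume that all the leading principal minors of the matrix
$(\bar v,X\bar v,\ldots,X^{n-1}\bar v)$ are nonzero.

We may rescale $e_j$ and add to it constant multiples of the $e_k$ with $k>j$,
since this preserves \eqref{H}. Doing so, we can arrange that $e_0,\ldots,e_j$
and $\bar v,\ldots,X^j\bar v$ have the same span in $L/tL$, and that
$$Xe_j\in e_{j+1}+\CC e_0+\ldots+\CC e_j+tL\qquad(e_n=0).$$

For $\varepsilon\in\CC^*$ let $g_\varepsilon$ be the continuous $\CC$-linear
automorphism of $M_\infty$ which multiplies $t^ie_j$ by $\varepsilon^{ni-j}$.
Put $X_\varepsilon=\varepsilon g_\varepsilon Xg_\varepsilon^{-1}$. This
multiplies the matrix coefficient of $X$ from $t^ie_j$ to $t^{i'}e_{j'}$ by
$\varepsilon^{1+n(i'-i)-(j'-j)}$. For the nonzero coefficients the exponent is
positive, except that it vanishes when $(i',j')=(i,j+1)$. So $X_\varepsilon$ is
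defined at $\varepsilon=0$, and $X_0(t^ie_j)=t^ie_{j+1}$.

We have
$t^iX^jg_\varepsilon^{-1}v=\varepsilon^{ni-j}g_\varepsilon^{-1}t^iX_\varepsilon^jv$.
Hence $\Delta(X,g_\varepsilon^{-1}v)$ differs from $\Delta(X_\varepsilon,v)$ by
a power of $\varepsilon$. The latter is a polynomial in $\varepsilon$. We are
reduced to proving that $\Delta(X_0,\cdot)\ne0$.

\subsection{A Toeplitz determinant}
Write $v=\sum u_{(i,j)}t^ie_j$ with independent variables $u_{(i,j)}$, and put
$u_\gamma=0$ if $\gamma$ has a negative coordinate. Then
$\Delta(X_0,v)=\det(u_{q-p})_{p\in\mathsf A,\,q\in\mathsf B}$. Up to sign, the
coefficient of $u_{(0,0)}^{|\mathsf A\cap\mathsf B|}$ in it is
$$\Delta'=\det(u_{q-p})_{p\in\mathsf A\setminus\mathsf B,\ q\in\mathsf B\setminus\mathsf A}.$$
For $p=(i,j)\in\mathsf A\setminus\mathsf B$ and
$q=(i',j')\in\mathsf B\setminus\mathsf A$ we have $a_j<i\leq b_j$ and
$b_{j'}<i'\leq a_{j'}$. In particular $j\ne j'$. If $j<j'$, then
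$i\leq b_j\leq b_{j'}<i'$, so $u_{q-p}\ne0$.

Put $\varphi(i,j)=i+Cj$ with $C\gg0$. List the two sets as $p_1,p_2,\ldots$ and
$q_1,q_2,\ldots$ in the increasing order of $\varphi$. By \eqref{dominance},
for every $k$ the region $j<k$ contains at least as many points $p_l$ as points
$q_l$. So the second coordinate of $p_l$ is smaller than that of $q_l$, and the
monomial $\prod_lu_{q_l-p_l}$ is nonzero.

The term of $\Delta'$ attached to a permutation $w$, if nonzero, determines the
number $\sum_l(\varphi(q_{w(l)})-\varphi(p_l))^2$. By the rearrangement
inequality this number is minimal only for $w=1$. So the term for $w=1$ does
not cancel, and $\Delta'\ne0$. (The use of a matching which is determined by
its differences comes from \cite{AFKL}.) This proves
Proposition~\ref{shear}.\qed

\section{General connections}\label{S:general}

\subsection{The initial bundle}\label{initial}
Let $M$ be as in Lemma~\ref{translate}. Choose a composition series of $M$, and
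refine it to a composition series of $M_\infty$. Let $L$ be the lattice given
by Proposition~\ref{cyclic}, and let $\Lam$ be the Deligne lattice. They induce
a bundle on each composition factor of $M$. These bundles are $r$-balanced by
Lemma~\ref{flags}, and their slopes lie in $(-1,1)$ by \eqref{slope}.

Thus the splitting type of $\operatorname{gr}E(\Lam,L)$ has the form $x+e$,
where the entries of $e$ lie in $(-1,1)$, and $x$ is a concatenation of
$r$-balanced vectors of mean zero. We will change $\Lam$, if necessary, so that
$e$ stays the same and $x$ becomes $\sigma$-balanced with
\begin{equation}\label{sigma}
\sigma\leq\frac{3r}4+\frac1n.
\end{equation}
If all the composition factors have rank at most $3n/4$, no change is needed,
by Lemma~\ref{balanced}(2).

\subsection{A large factor}
Suppose that a composition factor $U=M''/M'$ has rank $d>3n/4$. Let
$n_1,n_2=d,n_3$ be the ranks of $M'$, $U$, $M/M''$. Take $h,m$ and
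$V\subset U_0$ as in \ref{modif}, and put
$$\tau=\frac m{2d},\qquad\sigma=r-\tau.$$
We have $\frac r4-\frac1{4d}\leq\tau\leq\frac r4$. So $\sigma\geq3\tau$, and
\eqref{sigma} holds.

If the bundle induced on $U$ is $\sigma$-balanced, we keep $\Lam$. Otherwise we
replace $\Lam$ by the logarithmic lattice $\Lam+z^{-m}(\Lam\cap\widetilde V)$,
where $\widetilde V\subset M''_0$ is the preimage of $V$. This multiplies the
lattice of $M'$ by $z^{-m}$ and does not change the lattice of $M/M''$. On $U$
it performs the modification of \ref{modif}. So the new bundle on $U$ is
$\sigma$-balanced by Corollary~\ref{threequarters}, and its slope has grown by
$mh/d$.

In both cases $x$ now consists of three blocks of lengths $n_1,n_2,n_3$. The
middle block is $\sigma$-balanced. The outer blocks are $r$-balanced by
Lemma~\ref{balanced}(2). The means $(c_1,c_2,c_3)$ of the blocks are $(0,0,0)$
or $(m,mh/d,0)$.

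\begin{Lem}
The vector $x$ is $\sigma$-balanced.
\end{Lem}

\begin{proof}
Empty blocks are to be omitted in what follows. Let $\bar c$ be the mean of
$x$. Let a set $I$ of $k$ indices contain a fraction $\xi_i$ of the $i$-th
block. Put
$$S=\sum_{i=1}^3n_i^2\xi_i(1-\xi_i),\qquad
T_i=\xi_i(1-\xi_2)+\xi_2(1-\xi_i)\quad(i=1,3).$$
We have $T_i\geq|\xi_i-\xi_2|$ and $T_i\geq\xi_i(1-\xi_i)$. Moreover,
$$k(n-k)=\sum_{i,j}n_in_j\xi_i(1-\xi_j)\geq S+d(n_1T_1+n_3T_3).$$
On the other hand, $r=\sigma+\tau$ and $\sum_in_i(c_i-\bar c)=0$. Therefore
\begin{align*}
\delta_I(x)&\leq\frac\sigma2S+\sum_{i=1,3}\Big(\frac\tau2n_i^2\xi_i(1-\xi_i)
+n_i(c_i-\bar c)(\xi_i-\xi_2)\Big)\\
&\leq\frac\sigma2S+\sum_{i=1,3}n_iT_i\Big(\frac{\tau n_i}2+|c_i-\bar c|\Big).
\end{align*}
It remains to check that the last bracket is at most $\sigma d/2$.

If all $c_i$ vanish, then $c_i-\bar c=0$. Otherwise $\bar c=m(n_1+h)/n$. Since
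$n_1+n_3<n/4$, we get
$$|c_3-\bar c|\leq m\,\frac{n+n_1}{2n}\leq\frac{5m}8,\qquad
|c_1-\bar c|=m\,\frac{d-h+n_3}n\leq m\,\frac{n+n_3}{2n}\leq\frac{5m}8.$$
The second estimate is needed only when $n_1\geq1$, and it uses
$d-h\leq(d+n_1)/2$. As $m=2\tau d$ and $n_i\leq d/3$, the bracket is at most
$(\frac16+\frac54)\tau d\leq\frac32\tau d\leq\sigma d/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We have found a logarithmic $\Lam$ and a cyclic $r$-lattice $L$ such that
$\operatorname{gr}E(\Lam,L)$ has the splitting type $x+e$ promised in
\ref{initial}. By parts (3) and (1) of Lemma~\ref{balanced}, the bundle
$E(\Lam,L)$ is $(\sigma+4/n)$-balanced. Put $s=\lceil3r/4+7/n\rceil$. By
\eqref{sigma} we have $\sigma+4/n\leq s-2/n$. Proposition~\ref{shear} gives
$\beta(M)\leq r+s=\lceil7r/4+7/n\rceil$.\qed

\section{A lower bound}\label{S:lower}

\subsection{A self-extension}
Let $d\geq2r+6$. Let $U$ be the connection with a basis $y_0,\ldots,y_{d-1}$
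such that $\theta y_j=y_{j+1}$ for $j<d-1$ and $\theta y_{d-1}=z^{rd-1}y_0$.
Let $M'$ be a copy of $U$ with the basis $(y'_j)$. We define a connection
$M\supset M'$ of rank $2d$, with the basis $(y_j,y'_j)$, by
$$\theta y_j=y_{j+1}\quad(j<d-1),\qquad
\theta y_{d-1}=z^{rd-1}y_0+y'_0+y'_{d-1}.$$
We identify both $M'$ and $M/M'$ with $U$. The basis spans a logarithmic
lattice $\Lam_*$, and the vectors $t^{jr}y_j,t^{jr}y'_j$ span an $r$-lattice.
So $M$ defines a system \eqref{system} of size $n=2d$.

Let $\Psi$ be the $\CC[z,z^{-1}]$-linear endomorphism of $M$ which sends
$y_{d-1}$ to $y'_0$ and kills the other basis vectors. Let $R=r+s$ with
$0\leq2s<r$. We will show that $\Psi\Lam\subset\Lam$ for every logarithmic
$\Lam$, and that $\Psi L\subset tL$ for every $R$-lattice $L$. Then $\Psi$ is a
nonzero endomorphism of $E(\Lam,L)$ vanishing at $\infty$, so this bundle is
not trivial. By Lemma~\ref{translate}, this proves Proposition~\ref{lower}.

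\subsection{The point $0$}
The operator $\theta$ acts on $\Lam_*/z\Lam_*$ as a single nilpotent Jordan
block. We exploit this as in Bolibruch's counterexample to the
Riemann--Hilbert problem \cite{AB}. By \ref{lattices} we have $\Lam_*=W[[z]]$
and $\Lam_*\cap M'_0=W'[[z]]$, where $W$ and $W'\subset W$ are the generalized
kernels of $\theta$ in $M_0$ and $M'_0$.

Let $\Lam$ be logarithmic. Decomposing it into generalized eigenspaces of
$\theta$, we get $\Lam=\prod_kz^kW_k$ for an increasing sequence of
$\theta$-stable subspaces $W_k\subset W$. Let $k_0$ be the least $k$ with
$W_k\supset W'$. The $\theta$-stable subspaces of $W$ form a chain, so
$W_k\subset W'$ for $k<k_0$. Hence
$$z^{k_0}(\Lam_*\cap M'_0)\subset\Lam\subset M'_0+z^{k_0}\Lam_*.$$
Since $\Psi$ kills $M'_0$ and maps $\Lam_*$ into $\Lam_*\cap M'_0$, it
preserves $\Lam$.

\subsection{The point $\infty$}
Put $\nu=r-1/d$ and $\gamma=s+1/d$. Define a valuation on $U_\infty$ by
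$$\val\Big(\sum_jf_jy_j\Big)=\min_j(\ord_tf_j-j\nu),$$
and let $B(\omega)$ be the set of vectors of valuation at least $\omega$.
The operator $\theta$ lowers the valuation of every nonzero vector by exactly
$\nu$. So $t^R\theta$ raises it by exactly $\gamma$. For $u\ne0$ the valuations
of the vectors $(t^R\theta)^ju$, $0\leq j<d$, are distinct modulo $\ZZ$. Hence
these vectors form a basis, and no cancellation occurs in their linear
combinations. It follows that
\begin{equation}\label{ball}
\text{an $R$-lattice in $U_\infty$ which contains $u$ also contains }
B(\val u+(d-1)\gamma).
\end{equation}

Let $L\subset M_\infty$ be an $R$-lattice. Put $L'=L\cap M'_\infty$, and let
$L''$ be the image of $L$ in $(M/M')_\infty$. Both are $R$-lattices in
$U_\infty$. A $\CK_\infty$-linear section $\iota:U_\infty\to M_\infty$ gives
$C=\theta\iota-\iota\theta\in\End(U_\infty)$. A change of $\iota$ adds to
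$\tr C$ a series of the form $\theta f$, so $\ct\tr C$ does not depend on
$\iota$. The obvious section shows that $\ct\tr C=1$. Now choose $\iota$ with
$\iota(L'')\subset L$, so that $C(L'')\subset t^{-R}L'$. If we had
$L'\subset t^{R+1}L''$, then $\tr C$ would lie in $t\CO_\infty$. Therefore
$L'\not\subset t^{R+1}L''$.

Let $\omega$ be the minimal valuation of a vector in $L''$. By \eqref{ball},
$L''\supset B(\omega+(d-1)\gamma)$. So $L'$ contains a vector of valuation less
than $\omega+(d-1)\gamma+R+1$. Applying \eqref{ball} again, we get
$$tL'\supset B\big(\omega+2(d-1)\gamma+R+2\big).$$
On the other hand, $\Psi L\subset B(\omega+(d-1)\nu)$ inside $M'_\infty$.
Finally, $r-2s\geq1$ gives
$$(d-1)(\nu-2\gamma)=(d-1)\Big(r-2s-\frac3d\Big)\geq d-4\geq R+2.$$
Thus $\Psi L\subset tL'\subset tL$, and Proposition~\ref{lower} follows.\qed

\end{document}
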